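\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\def \a {\alpha}
\def \g {\gamma}
\def \d {\delta}
\def \e {\varepsilon}
\def \k {\kappa}
\def \n {\nabla}
\def \s {\sigma}
\def \th {\theta}
\def \w {\omega}
\def \p {\partial}
\def \ra {\rightarrow}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Self-similar collapse with $\a>1$]{On the range of scalings of a self-similar collapse in the incompressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 76B03; Secondary: 35Q31, 35B44}

\begin{abstract}
We study self-similar blow-up for the incompressible Euler equations in $\R^N$ at the velocity rate $(T-t)^{-\a/(1+\a)}$. We prove that for $\a>1$ every profile of sublinear growth is constant. The profile is assumed to be $C^1$ if $N=3$ and $C^2$ if $N\geq 4$. No integrability, symmetry or outgoing property at stagnation points is required. This lowers the threshold $\a>N/2$ of Chae and Shvydkoy to $\a>1$ for such profiles, and covers the energy conservative scaling. The proof uses only a one-sided bound on the radial velocity over a sequence of spheres, and under this bound the threshold is sharp. For $\a=1$ and $N=3$, a rotational $C^3$ profile must have uncountably many closed streamlines.
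\end{abstract}

\maketitle

\section{Introduction}

Self-similar blow-up for the Navier-Stokes equations can occur in one scaling only, and it was ruled out under natural assumptions by Ne\v{c}as, R\r{u}\v{z}i\v{c}ka and \v{S}ver\'ak \cite{nrs} and by Tsai \cite{tsai}. The Euler equations
\begin{equation}\label{ee}
u_t+u\cdot\n u+\n p=0,\qquad \n\cdot u=0
\end{equation}
admit a whole family of scalings, and the first question is which of them can support a singularity. Some do: Elgindi \cite{elgindi} found self-similar solutions with H\"older continuous vorticity, and further ones were constructed by Chen \cite{chen} and by Shao, Wei, Zhang and Zhang \cite{swzz}.

To fix the setting, let $N\geq3$, $\a>-1$ and $\g=\frac1{1+\a}$. A solution of \eqref{ee} is locally self-similar near $(x^*,T)$ if
\begin{equation}\label{ansatz}
u(x,t)=\frac{v(y)}{(T-t)^{1-\g}},\qquad p(x,t)=\frac{q(y)}{(T-t)^{2-2\g}},\qquad y=\frac{x-x^*}{(T-t)^{\g}},
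\end{equation}
for $|x-x^*|<\rho_0$ and all $t<T$ close to $T$. Then
\begin{equation}\label{ss}
(1-\g)v+\g\, y\cdot\n v+v\cdot\n v+\n q=0,\qquad \n\cdot v=0\qquad\text{in }\R^N.
\end{equation}
By a \emph{profile} we mean a field $v\in C^1_{loc}(\R^N)$ which solves \eqref{ss} with some $q$, necessarily in $C^1_{loc}$. The value $\a=N/2$ conserves energy, and $\a=1$, or $\g=\frac12$, conserves circulation.

Following the work of Chae \cite{chae}, Chae and Shvydkoy \cite{cs} proved that a profile $v\in L^p$, $3\leq p\leq\infty$, with its associated pressure vanishes if $-1<\a\leq N/p$ or $\a>N/2$. For $\a=N/2$ they excluded $L^2$ profiles with $|y|^{-N-1+\d}\lesssim|v|\lesssim|y|^{1-\d}$. In the remaining window, the energy method gives information on the behavior of $v$ at infinity, see Shvydkoy \cite{shv} and Bronzi and Shvydkoy \cite{bs}, but it does not exclude the natural decay $|v|\sim|y|^{-\a}$. Chae and Wolf \cite{cw} settled the case $\a=N/2$ for $v\in L^2$, $\n v\in L^\infty$, even for discretely self-similar solutions.

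The work closest to ours is that of Constantin, Ignatova and Vicol \cite{civ}. They consider $C^2$ profiles in $\R^3$ with the natural far-field bounds, and exclude $\a>1$ in two cases: when $\g y+v$ has a local outgoing property at its zeros, and when $v$ is axisymmetric. In \cite{civ2} the axisymmetric result is extended to sublinear profiles of lower regularity. As stressed in \cite{civ}, $\a>1$ is the range in which viscosity is of lower order, so that an Euler profile might give rise to a Navier-Stokes singularity.

In this paper we exclude the range $\a>1$ without either of these structural assumptions. Our only condition at infinity is that there is no inflow, in self-similar variables, through some large spheres:
\begin{equation}\label{noin}
y\cdot v(y)\geq-\g|y|^2\quad\text{for }|y|=R_j,\quad\text{for some sequence }R_j\ra\infty.
\end{equation}
It holds, with strict inequality, whenever $v=o(|y|)$. We prove the following.
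\begin{itemize}
\item[(i)] If $N=3$ and $\a>1$, every profile satisfying \eqref{noin} has the form $v=Ay+b$ with a symmetric matrix $A$ (Theorem~\ref{t:3d}).
\item[(ii)] The same is true in every dimension if $v\in C^2_{loc}$ and \eqref{noin} is strict (Theorem~\ref{t:nd}).
\end{itemize}
In particular, sublinear profiles are constant, and the theorem of \cite{cs} extends from $\a>N/2$ to $\a>1$ for profiles which obey \eqref{noin}. For $p=\infty$ this last condition is automatic. For $p=N=3$ the two ranges meet, and all $\a>-1$ are excluded. In the original variables, an isolated singularity of a finite energy solution cannot be locally self-similar with $\a>1$ (Corollary~\ref{c:phys}).

Statement (i) is false for every $-1<\a\leq1$, see example \eqref{example}. At the endpoint we have a substitute.
\begin{itemize}
\item[(iii)] If $N=3$, $\a=1$, and a $C^3$ profile satisfies \eqref{noin}, then either $v$ is as in (i), or $\frac12y+v$ has uncountably many closed streamlines (Theorem~\ref{t:crit}).
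\end{itemize}

We start, as in \cite{civ}, from the flow of $V=\g y+v$, the self-similar Bernoulli function, and the Weber and Kelvin formulas. For $\a>1$ the backward trajectories approach the zero set of $V$, while circulation grows exponentially along them. The difficulty is that the zero set may be an arbitrary compact set containing saddles, so there is no uniform bound on the stretching. In three dimensions we show that almost no trajectory accumulates at a saddle. The tools are classical: a convergence argument of {\L}ojasiewicz type, in the spirit of Hale and Raugel \cite{hr}, and the cone argument behind the center-stable manifold theorem \cite{shub}. In higher dimensions we work near the highest level of the Bernoulli function that carries vorticity. There we combine the one-dimensional case of Yomdin's reparametrization lemma \cite{yomdin} with an iteration of De Giorgi type. Yomdin's lemma needs many derivatives, and these come from the fact that $V$ is nearly harmonic where circulations are small.

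Three questions remain open. We do not know whether \eqref{noin} can be replaced by $v\in L^p$ alone when $p<\infty$, or whether $C^1$ regularity suffices for $N\geq4$. Nor do we decide whether decaying profiles exist for $N/p<\a\leq1$; the examples showing sharpness of (i) are not sublinear.

\section{Technical preliminaries}

\subsection{The Bernoulli function}
Let $v$ be a profile, and put
\[
V=\g y+v,\qquad \k=1-2\g=\frac{\a-1}{\a+1},\qquad H=\frac{|V|^2}{2}+q-\frac{\g(1-\g)}{2}|y|^2 .
\]
Thus $\diver V=N\g>0$, and $\k>0$ exactly when $\a>1$. We write $DV=(\p_jV_i)$, and denote the vorticity tensor by $\w=DV^\top-DV$. Equation \eqref{ss} reads
\[
DV\,V+\k V+\n\Big(q-\frac{\g(1-\g)}{2}|y|^2\Big)=0,
\]
or equivalently
\begin{equation}\label{eta}
\eta:=\k V+\n H=\w V.
\end{equation}
Since $\w$ is antisymmetric, $V\cdot\n H=-\k|V|^2$. Also, $|\eta|+|\n H|\leq C|V|$ on bounded sets. From the definition of $\eta$ and the constancy of $\diver V$ we have, in the sense of distributions,
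\begin{equation}\label{elliptic}
\k\,\w_{ij}=\p_i\eta_j-\p_j\eta_i,\qquad \k\,\Delta V=\Delta\eta-\n\diver\eta .
\end{equation}
So if $\k\neq0$ and $\eta\equiv0$, then $v$ is irrotational.

\subsection{The backward flow}
From now on \eqref{noin} is assumed, and $t$ denotes the backward self-similar time. Let $X_t$ be the flow of $-V$:
\[
\p_tX_t(a)=-V(X_t(a)),\qquad X_0(a)=a.
\]
By \eqref{noin}, $V\cdot y\geq0$ on the sphere $|y|=R_j$. Hence $\p_t|X_t|\leq C(|X_t|-R_j)$ just outside this sphere, and by Gr\"onwall's lemma no orbit leaves the closed ball of radius $R_j$. Thus all orbits are bounded for $t\geq0$, and $X_t$ is a $C^1$ diffeomorphism of $\R^N$ onto an open set. Being an open map, it also sends the open ball $B_{R_j}$ into itself. Note that
\begin{equation}\label{push}
V(X_t(a))=DX_t(a)V(a).
\end{equation}

The next lemma restates the Bernoulli and Weber identities (cf.\ \cite{civ}) in a form which needs only one derivative of $v$.

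\begin{lemma}\label{l:weber}
For all $a\in\R^N$ and $t\geq0$,
\begin{align}
H(X_t(a))&=H(a)+\k\int_0^t|V(X_s(a))|^2\,ds,\label{bern}\\
DX_t(a)^\top\eta(X_t(a))&=e^{\k t}\eta(a).\label{weber}
\end{align}
\end{lemma}

\begin{proof}
The first identity follows from $V\cdot\n H=-\k|V|^2$. Let $J=DX_t(a)$, so that $\p_tJ=-DV\,J$, with all fields evaluated at $X_t(a)$. Then
\[
\p_t(J^\top V)=-J^\top(DV^\top V+DV\,V).
\]
Differentiating \eqref{bern} in $a$ and then in $t$ gives $\p_t(J^\top\n H)=2\k J^\top DV^\top V$. Therefore $\p_t(J^\top\eta)=\k J^\top\w V=\k J^\top\eta$.
\end{proof}

In particular, for every $C^1$ curve $\s$, closed or not,
\begin{equation}\label{kelvin}
\int_\s\eta\cdot dy=e^{-\k t}\int_{X_t\circ\s}\eta\cdot dy .
\end{equation}

\subsection{Irrotational profiles}

\begin{lemma}\label{l:irrot}
An irrotational profile satisfying \eqref{noin} has the form $v=Ay+b$, with $A$ symmetric and traceless.
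\end{lemma}

\begin{proof}
Write $v=\n h$ with $h$ harmonic. The function $g=y\cdot\n h$ is harmonic and $g(0)=0$, so it has mean zero on spheres about the origin. By \eqref{noin}, the mean of $|g|$ over $|y|=R_j$ is at most $2\g R_j^2$. Interior estimates give $\n^3g=0$. Expanding $h$ in homogeneous harmonics, we see that it is a polynomial of degree at most two.
\end{proof}

\section{Exclusions in the range $\a>1$}

\subsection{Three dimensions}

\begin{theorem}\label{t:3d}
Let $N=3$ and $\a>1$, and let $v\in C^1_{loc}$ be a profile satisfying \eqref{noin}. Then $v=Ay+b$ with $A$ symmetric and traceless.
\end{theorem}

Nothing is assumed about the stagnation set $Z=\{V=0\}$. We call $z\in Z$ a \emph{saddle} if $DV(z)$ has an eigenvalue with negative real part. Such points are incompatible with the outgoing property of \cite{civ}. The three lemmas below hold in every dimension.

Suppose $\k>0$ and fix $a$. By \eqref{bern}, $H(X_t(a))$ increases to a finite limit $H_\infty$, and $\int_0^\infty|V(X_t(a))|^2dt<\infty$. The integrand is Lipschitz in $t$, so it tends to zero. Hence the limit set $\Lambda(a)$ of the orbit is a nonempty compact connected subset of $Z$, on which $H=H_\infty$.

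\begin{lemma}\label{l:nosaddle}
Let $\k>0$. If $\Lambda(a)$ contains no saddle, then $\eta(a)=0$.
\end{lemma}

\begin{proof}
For $z\in\Lambda(a)$ the norm of $DX_t(z)=e^{-tDV(z)}$ grows at most polynomially. So there is a time $\tau_z\geq1$ such that $\|DX_{\tau_z}\|<e^{\k\tau_z/2}$ at $z$, and hence on a neighborhood $O_z$ of $z$. The orbit lies in the union of the $O_z$ for all $t\geq t_0$. Given $t_k\geq t_0$, pick $z$ with $X_{t_k}(a)\in O_z$ and put $t_{k+1}=t_k+\tau_z$. By the chain rule, $\|DX_{t_k}(a)\|\leq Ce^{\k t_k/2}$. Since $\eta$ is bounded on the orbit, \eqref{weber} gives $|\eta(a)|\leq Ce^{-\k t_k/2}\ra0$.
\end{proof}

\begin{lemma}\label{l:conv}
Let $\k>0$. If $\rank DV(z)\geq N-1$ for some $z\in\Lambda(a)$, then $X_t(a)\ra z$.
\end{lemma}

\begin{proof}
Suppose $\Lambda(a)\neq\{z\}$. Let $w$ consist of $N-1$ components of $V$ whose gradients at $z$ are independent. Complete it by an affine function $x$ to a $C^1$ coordinate system $(x,w)$ near $z$. In this chart $\Lambda(a)$ lies on the axis $w=0$. Since $\Lambda(a)$ is connected and is not a point, it contains an interval of the axis. Let $z'$ be an interior point of that interval and $O$ a small ball centered at $z'$.

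For $y\in O$, the point $y'$ with coordinates $(x(y),0)$ belongs to $\Lambda(a)$, and $|y-y'|\leq C|w(y)|\leq C|V(y)|$. On the segment from $y'$ to $y$ we have $|\n H|\leq C|V|\leq C|y-y'|$, because $V(y')=0$. As $H(y')=H_\infty$, we obtain
\[
|H(y)-H_\infty|\leq C|V(y)|^2,\qquad y\in O.
\]
The orbit is not stationary, so $E(t)=H_\infty-H(X_t(a))>0$. While the orbit is in $O$,
\[
-\frac{d}{dt}\sqrt{E}=\frac{\k|V|^2}{2\sqrt E}\geq c\,|V|=c\,|\p_tX_t(a)|.
\]
Thus an arc of the orbit which starts at time $t_0$ and stays in $O$ has length at most $\sqrt{E(t_0)}/c$. We can choose $t_0$ so that both this quantity and $|X_{t_0}(a)-z'|$ are less than a quarter of the radius of $O$. Then the orbit never leaves $O$ after time $t_0$ and has finite length. So it converges, and $\Lambda(a)$ is a point, a contradiction.
\end{proof}

\begin{lemma}\label{l:null}
For any $\a>-1$, the set of points $a$ whose orbit converges to a saddle has Lebesgue measure zero.
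\end{lemma}

\begin{proof}
Let $z$ be a saddle and $M=-DV(z)$. Choose $\mu>0$ so that $M-\mu$ has no eigenvalue on the imaginary axis and at least one to the right of it. Write $\xi=\xi^++\xi^-$ for the splitting into the unstable and stable subspaces of $M-\mu$, and consider the quadratic form
\[
Q(\xi)=\int_{-\infty}^0|e^{s(M-\mu)}\xi^+|^2ds-\int_0^\infty|e^{s(M-\mu)}\xi^-|^2ds .
\]
There is a vector $e$ with $Q(e)>0$. Along solutions of $\dot\xi=M\xi$ we have
\[
\frac{d}{dt}Q(\xi)=2\mu Q(\xi)+|\xi^+|^2+|\xi^-|^2 .
\]
Hence $\frac{d}{dt}Q(\xi)\geq2\mu Q(\xi)$ along solutions of $\dot\xi=M(t)\xi$, provided $M(t)$ stays close enough to $M$. The difference of two orbits lying in a sufficiently small closed ball $\overline{O_z}$ about $z$ solves an equation of this kind.

Let $F_z$ be the closed set of points whose orbit stays in $\overline{O_z}$ for all $t\geq0$. If $a,a'\in F_z$, then $Q(a-a')\leq0$, since otherwise $X_t(a)-X_t(a')$ would be unbounded. So $F_z$ meets each line parallel to $e$ at most once, and is null by Fubini's theorem. Countably many of the open balls $O_z$ cover all saddles. The set in question is contained in the union of the null sets $X_n^{-1}(F_z)$, taken over these balls and over $n\in\mathbb N$.
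\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3d}]
The trace of $DV$ is positive. Therefore at a saddle there is also an eigenvalue with positive real part, and $\rank DV\geq2=N-1$. By Lemma~\ref{l:conv}, an orbit which accumulates at a saddle converges to it. By Lemma~\ref{l:null}, for almost every $a$ the set $\Lambda(a)$ contains no saddle, and then $\eta(a)=0$ by Lemma~\ref{l:nosaddle}. Since $\eta$ is continuous, $\eta\equiv0$. It remains to apply \eqref{elliptic} and Lemma~\ref{l:irrot}.
\end{proof}

\subsection{Arbitrary dimension}
For $N\geq4$ a saddle may have rank less than $N-1$, and we cannot prevent an orbit from drifting along a continuum of such points. The next theorem is proved by a different method.

\begin{theorem}\label{t:nd}
Let $N\geq3$ and $\a>1$, and let $v\in C^2_{loc}$ be a profile satisfying \eqref{noin} with strict inequality. Then $v=Ay+b$ with $A$ symmetric and traceless.
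\end{theorem}

Given an integer $r\geq2$ and $\d>0$, we call a $C^r$ curve $\s:[0,1]\ra\R^N$ \emph{admissible} if $|\s^{(k)}|\leq\d$ for $1\leq k\leq r$. The restriction of a curve to a subinterval is always reparametrized affinely by $[0,1]$. The following lemma is due to Yomdin \cite{yomdin}. We include its short proof.

\begin{lemma}\label{l:yomdin}
Let $|\s^{(r)}|\leq K\d$ with $K\geq1$, and let $y_0\in\R^N$. Then the set $\{\th:|\s(\th)-y_0|\leq3\d\}$ can be covered by at most $C_rK^{1/r}$ closed intervals with disjoint interiors, on each of which $\s$ is admissible. The constant $C_r$ depends only on $r$.
\end{lemma}

\begin{proof}
Dividing $[0,1]$ into $\lceil K^{1/r}\rceil$ equal parts reduces the claim to the case $K=1$. Let $P$ be the Taylor polynomial of $\s$ of degree $r-1$ at $0$. Then $|(\s-P)^{(k)}|\leq\d$ for $0\leq k\leq r$. Our set is contained in $\{\th\in[0,1]:|P(\th)-y_0|^2\leq16\d^2\}$, which is a union of at most $2r$ disjoint closed intervals. Restrict to one of them. All norms on polynomials of degree less than $r$ are equivalent, so $|P^{(k)}|\leq c_r\d$ and $|\s^{(k)}|\leq(c_r+1)\d$ for $1\leq k\leq r$. A further division into $\lceil c_r+1\rceil$ equal parts gives admissible curves.
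\end{proof}

We turn to the proof of Theorem~\ref{t:nd}. Let $B$ be one of the open balls $B_{R_j}$. It suffices to show that $\eta=0$ in $B$. Suppose, on the contrary, that
\[
G=\{y\in B:\eta(y)\neq0\}
\]
is nonempty, and add a constant to $q$ so that $\sup_GH=0$. For $h>0$ put
\[
D(h)=\{y\in B:H(y)>-h\}.
\]
By Lemma~\ref{l:weber}, both $G$ and $D(h)$ are mapped into themselves by $X_t$. We will find $h>0$ with $\eta=0$ on $D(h)$, which contradicts the normalization of $H$.

\subsubsection{Choice of parameters}
Let $L=\sup_B\|DV\|$. Fix first $r\geq2$ and then $\tau\geq1$ so that
\begin{equation}\label{param}
\frac Lr\leq\frac\k2,\qquad 2C_re^{-\k\tau/2}\leq2^{-r-3}.
\end{equation}
The last parameter $\d>0$ will be taken small. All constants below may depend on $v$, $\a$, $B$, $r$ and $\tau$. They do not depend on $\d$, on the indices $j,n$, or on the curves considered. Put
\[
h_0=\frac{\k\d^2}{\tau},\qquad h_n=\frac{1+2^{-n}}{2}\,h_0,\qquad D_n=D(h_n).
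\]
If $y\in G\cap D_0$, then $H\leq0$ along the whole orbit of $y$, so \eqref{bern} gives $\k\int_0^\infty|V(X_t(y))|^2dt\leq h_0$. We apply the Cauchy-Schwarz inequality, and also the bound $|V(X_t(y))|\geq e^{-Lt}|V(y)|$ for $0\leq t\leq1$. The result is that such points are slow:
\begin{equation}\label{slow}
|X_t(y)-y|\leq\d\quad(0\leq t\leq\tau),\qquad |V(y)|\leq e^L\d,\qquad y\in G\cap D_0.
\end{equation}
Define
\[
M_n=\sup\Big\{\Big|\int_\s\eta\cdot dy\Big|:\ \s\text{ is admissible and lies in }D_n\Big\}.
\]
By \eqref{eta} and \eqref{slow}, $|\eta|\leq C_0\d$ on $D_0$ for some $C_0>0$, and hence $M_0\leq C_0\d^2$. We claim that, if $\d$ is small enough,
\begin{equation}\label{claim}
M_n\leq m_n:=C_0\d^2\,2^{-(r+2)n}\qquad\text{for all }n\geq0.
\end{equation}
It will follow that $\eta$ integrates to zero over every short segment in the open set $D(h_0/2)$. Then $\eta=0$ there, as desired.

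Assume that $M_j\leq m_j$ for all $j\leq n$, and let $\s$ be an admissible curve in $D_{n+1}$. We have to bound $|\int_\s\eta\cdot dy|$ by $m_{n+1}$. We may assume that $\s$ passes through a point $y_0\in G$. The set
\[
\Sigma=\{X_t(\s(\th)):0\leq t\leq\tau,\ 0\leq\th\leq1\}
\]
lies in $D_{n+1}$ and, by \eqref{slow}, within distance $(e^{L\tau}+1)\d$ of $y_0$. Since \eqref{noin} is strict, $V$ does not vanish on $\p B$. As $|V(y_0)|\leq e^L\d$, for small $\d$ the ball of radius $(e^{L\tau}+2)\d$ about $y_0$ is contained in $B$. On this ball
\begin{equation}\label{smallV}
|V|+|\n H|\leq C_1\d .
\end{equation}
Put $d_j=c\,2^{-j}\d$, where $c=\min\{\frac12,\frac{\k}{8C_1\tau}\}$. Then $2d_jC_1\d\leq2^{-j-2}h_0=h_j-h_{j+1}$. Consequently,
\begin{equation}\label{nbhd}
\text{the open $2d_j$-neighborhood of $\Sigma$ lies in $D_j$, for }0\leq j\leq n.
\end{equation}
Let $\mathcal U$ be the open $d_n$-neighborhood of $\Sigma$.

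\subsubsection{A smooth approximation of the field}
For $g\in C_0^\infty(B_1)$ write $g_\rho=\rho^{-N}g(\cdot/\rho)$. Let $y\in\mathcal U$, $j\leq n$ and $\rho\leq d_j$. By \eqref{nbhd}, the ball $B_\rho(y)$ lies in $D_j$, and every segment in it is admissible. So the primitive of $\eta_i$ along a chord parallel to the $i$th axis is bounded by $m_j$. Integrating by parts along these chords, we get
\begin{equation}\label{avg}
|\eta*g_\rho(y)|\leq C_g\,\frac{m_j}{\rho}.
\end{equation}

Fix a radial $\phi\in C_0^\infty(B_1)$ with $\phi\geq0$ and $\int\phi=1$. The function $\phi-\phi_{1/2}$ is radial with mean zero, so it equals $\Delta\psi$ for some $\psi\in C_0^\infty(B_1)$. Hence
\[
W_\rho:=V*\phi_\rho-V*\phi_{\rho/2}=\rho^2\,(\Delta V)*\psi_\rho .
\]
We estimate this in two ways: by \eqref{elliptic} and \eqref{avg}, with all derivatives placed on $\psi_\rho$, and by the boundedness of $\Delta V$ on $B$. For $0\leq k\leq r$, $j\leq n$ and $\rho\leq d_j$ we obtain
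\begin{equation}\label{dyadic}
|\n^kW_\rho|\leq C\min\{m_j\rho^{-1-k},\ \rho^{2-k}\}\qquad\text{on }\mathcal U.
\end{equation}

Let
\[
\tilde V=V*\phi_{d_n}=V*\phi_{d_0}-\sum_{j<n}W_{d_j}.
\]
On $\mathcal U$ we have $\|D\tilde V\|\leq L$. For $2\leq k\leq r$ we use $|\n^k(V*\phi_{d_0})|\leq Cd_0^{2-k}$, \eqref{dyadic} and the definition of $m_j$ to find
\begin{equation}\label{smooth}
\d^{k-1}|\n^k\tilde V|\leq C\d+C\sum_{j=0}^\infty\min\{2^{-j},2^{rj}\d\}=:\e(\d)\qquad\text{on }\mathcal U.
\end{equation}
Here $\e(\d)\ra0$ as $\d\ra0$, and $\e(\d)$ does not depend on $n$.

Next let $\ell=\min\{d_n,m_n^{1/3}\}$. We claim that
\begin{equation}\label{two}
|V-\tilde V|\leq C\ell^2,\qquad |\w|\leq C\,\frac{m_n}{\ell^2}\qquad\text{on }\mathcal U.
\end{equation}
Indeed, $\tilde V-V$ is the sum of $W_\rho$ over $\rho=2^{-i}d_n$, $i\geq0$. By \eqref{dyadic}, the terms with $\rho\leq\ell$ contribute at most $C\ell^2$. Terms with $\rho>\ell$ are present only if $\ell^3=m_n$, and they contribute at most $Cm_n/\ell=C\ell^2$. As for the vorticity, \eqref{elliptic} and \eqref{avg} give $|\w*\phi_\ell|\leq Cm_n/\ell^2$. Since $\w$ is Lipschitz, $|\w-\w*\phi_\ell|\leq C\ell\leq Cm_n/\ell^2$.

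The product of the two bounds in \eqref{two} is linear in $m_n$. This is the reason for the $C^2$ assumption.

\subsubsection{Comparison of the two flows}
Let $\tilde X_t$ be the flow of $-\tilde V$. By \eqref{two} and Gr\"onwall's lemma,
\begin{equation}\label{close}
|\tilde X_t(\s(\th))-X_t(\s(\th))|\leq C\ell^2,\qquad0\leq t\leq\tau,
\end{equation}
as long as $\tilde X_t(\s(\th))$ remains in $\mathcal U$. But $\ell^2\leq\d\,d_n$, so for small $\d$ the right hand side is less than $d_n$. Thus \eqref{close} holds up to time $\tau$. Put $\tilde\s=\tilde X_\tau\circ\s$. We need three properties of this curve.

First,
\begin{equation}\label{deriv}
|\tilde\s^{(k)}|\leq2e^{L\tau}\d,\qquad1\leq k\leq r.
\end{equation}
To see this, let $\xi_k=\p_\th^k\,\tilde X_t(\s(\th))$. Then $\p_t\xi_k+D\tilde V\xi_k$ is a finite sum of terms $\n^i\tilde V[\xi_{k_1},\dots,\xi_{k_i}]$ with $i\geq2$ and $k_1+\dots+k_i=k$. Suppose $|\xi_l|\leq2e^{L\tau}\d$ on $[0,\tau]$ for all $l<k$. By \eqref{smooth}, these terms are at most $C\e(\d)\d$. So $|\xi_k|\leq e^{L\tau}(1+C\e(\d))\d$, and \eqref{deriv} follows by induction for small $\d$.

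Second,
\begin{equation}\label{stokes}
\Big|\int_{X_\tau\circ\s}\eta\cdot dy-\int_{\tilde\s}\eta\cdot dy\Big|\leq C\d\,m_n .
\end{equation}
Join $X_\tau(\s(\th))$ to $\tilde\s(\th)$ by a segment for each $\th$. Both curves have speed at most $C\d$. By \eqref{close}, the resulting surface lies in $\mathcal U$ and has parametrized area at most $C\d\ell^2$, and its two end segments have length at most $C\ell^2$. The field $\eta=\w V$ is $C^1$. By \eqref{elliptic}, \eqref{smallV} and \eqref{two}, on $\mathcal U$ its curl is bounded by $Cm_n/\ell^2$, and $|\eta|\leq C\d m_n/\ell^2$. Now \eqref{stokes} follows from the Stokes theorem.

Third,
\begin{equation}\label{local}
\eta(\tilde\s(\th))\neq0\quad\Longrightarrow\quad|\tilde\s(\th)-y_0|\leq3\d .
\end{equation}
Indeed, follow the field $+V$ from $\tilde\s(\th)$ for time $\tau$. By \eqref{close} and Gr\"onwall's lemma, at time $t$ this trajectory is within $C\ell^2<d_n$ of $X_{\tau-t}(\s(\th))$. So it stays in $\mathcal U$, and ends at a point $y\in D_n$ with $|y-\s(\th)|<\d$ and $X_\tau(y)=\tilde\s(\th)$. By \eqref{weber}, $y\in G$. Then \eqref{slow} gives $|\tilde\s(\th)-y|\leq\d$. Finally, $|\s(\th)-y_0|\leq\d$.

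\subsubsection{Conclusion of the proof}
Apply Lemma~\ref{l:yomdin} to $\tilde\s$ with $K=2e^{L\tau}$, as allowed by \eqref{deriv}. By \eqref{param} we get at most $2C_re^{\k\tau/2}$ admissible pieces, and all of them lie in $\mathcal U\subset D_n$. By \eqref{local}, $\eta$ vanishes on the rest of $\tilde\s$. Hence
\[
\Big|\int_{\tilde\s}\eta\cdot dy\Big|\leq2C_re^{\k\tau/2}m_n .
\]
Combining this with \eqref{kelvin}, \eqref{stokes} and \eqref{param}, we arrive at
\[
\Big|\int_\s\eta\cdot dy\Big|\leq\big(2C_re^{-\k\tau/2}+C\d\big)m_n\leq2^{-r-2}m_n=m_{n+1}
\]
for small $\d$. None of the smallness conditions on $\d$ depends on $n$ or $\s$, so \eqref{claim} is proved. Thus $\eta\equiv0$, and Theorem~\ref{t:nd} follows from \eqref{elliptic} and Lemma~\ref{l:irrot}. \qed

\subsection{Implications for $L^p$ profiles and finite energy solutions}
In this subsection profiles are of class $C^1_{loc}$ if $N=3$ and $C^2_{loc}$ if $N\geq4$. Following \cite{cs}, the pressure associated with $v\in L^p$ is the solution of $\Delta q=-\p_i\p_j(v_iv_j)$ which lies in $L^{p/2}$, or in $BMO$ if $p=\infty$.

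\begin{corollary}\label{c:lp}
\begin{itemize}
\item[(a)] If $\a>1$ and $v=o(|y|)$ at infinity, then $v$ is constant.
\item[(b)] Let $v\in L^p$, $3\leq p\leq\infty$, with the associated pressure. If $p<\infty$, assume also \eqref{noin}, with strict inequality when $N\geq4$. If $-1<\a\leq N/p$ or $\a>1$, then $v=0$. In particular, for $3\leq p\leq N$ this holds for all $\a>-1$.
\end{itemize}
\end{corollary}

\begin{proof}
For $\a>1$, Theorems~\ref{t:3d} and \ref{t:nd} give $v=Ay+b$. In both (a) and (b) we must have $A=0$. If $v\in L^p$ with $p<\infty$, then $b=0$. If $p=\infty$, then $\n q=-(1-\g)b$ and $q\in BMO$, so again $b=0$. The range $-1<\a\leq N/p$ in (b) is the theorem of Chae and Shvydkoy \cite{cs} stated in the introduction.
\end{proof}

The additional hypothesis in (b) holds if $|\n v|\lesssim|y|^{1+p/N}$ at infinity. Indeed, suppose $|v(y)|\geq\e|y|$ at a distant point $y$. Then $|v|\geq\e|y|/2$ on a ball of radius $c\e|y|^{-p/N}$ about $y$, and this ball contributes at least $c'\e^{p+N}$ to $\int|v|^p$. So $v\in L^p$ forces $v=o(|y|)$.

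Part (a) applies to $\a=N/2$. In three dimensions it removes the lower bound on $|v|$ from the theorem of \cite{cs} for this scaling, and for exactly self-similar solutions it weakens the Lipschitz condition of \cite{cw}.

\begin{corollary}\label{c:phys}
Let $u$ be a solution of the form \eqref{ansatz} with $\a>1$ and $v\not\equiv0$, whose energy in the ball $|x-x^*|<\rho_0$ stays bounded as $t\ra T$. Then for every $0<\rho<\rho_0$,
\[
\liminf_{t\ra T}\ (T-t)\max_{|x-x^*|=\rho}|u(x,t)|\geq\frac{\rho}{1+\a}.
\]
In particular, $u$ becomes unbounded on every small sphere about $x^*$.
\end{corollary}

\begin{proof}
For $|x-x^*|=\rho$ we have $|v(y)|/|y|=(T-t)|u(x,t)|/\rho$. If the conclusion fails, then $|v|<\g|y|$ on a sequence of spheres with radii tending to infinity. So \eqref{noin} holds strictly, and
\[
u=\frac{A(x-x^*)}{T-t}+\frac{b}{(T-t)^{1-\g}}.
\]
The energy of this field in the ball is bounded only if $A=0$ and $b=0$.
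\end{proof}

\section{The critical scaling $\a=1$}

Let us first check that the threshold is sharp. For a constant $f\neq0$, consider the classical strained rotation
\begin{equation}\label{example}
v=\Big(-\frac{y_1}{2}-fy_2,\ -\frac{y_2}{2}+fy_1,\ y_3,\ 0,\dots,0\Big).
\end{equation}
A traceless linear field $v=Ay$ solves \eqref{ss}, for any $\a$, if and only if $A+A^2$ is symmetric (see \cite{bs}). In our case this matrix is diagonal. Moreover,
\[
y\cdot V=\Big(\g-\frac12\Big)(y_1^2+y_2^2)+(\g+1)y_3^2+\g\sum_{i>3}y_i^2 .
\]
So \eqref{example} is a smooth rotational profile which satisfies \eqref{noin} for all $-1<\a\leq1$, strictly if $\a<1$. For $\a=1$ and $N=3$, every circle about the origin in the plane $y_3=0$ is a closed streamline of $V$. The next theorem shows that such a family is unavoidable. Its proof is modeled on Arnold's analysis of the Bernoulli surfaces of steady flows \cite{arnold}.

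\begin{theorem}\label{t:crit}
Let $N=3$ and $\a=1$, and let $v\in C^3_{loc}$ be a profile satisfying \eqref{noin}. If $V=\frac12y+v$ has at most countably many nonconstant periodic orbits, then $v=Ay+b$ with $A$ symmetric and traceless.
\end{theorem}

\begin{proof}
Let $\Omega=\curl v$. Since $\k=0$, equation \eqref{eta} reads $\n H=V\times\Omega$, so $H\in C^3$. The curl of \eqref{ss} gives $V\cdot\n\Omega-\Omega\cdot\n V=-\frac32\Omega$, which integrates to the Cauchy formula
\begin{equation}\label{cauchy}
\Omega(X_t(a))=e^{3t/2}DX_t(a)\Omega(a).
\end{equation}

We first show that $H$ is constant. If not, by Sard's theorem its range contains uncountably many regular values. Let $S$ be the level surface of one of them. The fields $V$ and $\Omega$ are tangent to $S$ and linearly independent on it. Orbits in $S$ are bounded, so by Birkhoff's recurrence theorem there are $y\in S$ and $t_k\ra\infty$ with $X_{t_k}(y)\ra y$. Let $\Psi_s$ be the local flow of $\Omega$. By \eqref{cauchy},
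\[
X_t(\Psi_s(y))=\Psi_{se^{-3t/2}}(X_t(y))
\]
for $t\geq0$ and small $s$. The map $(t,s)\mapsto X_t(\Psi_s(y))$ is a chart of $S$ near $y$. Therefore $X_\tau(y)=\Psi_s(y)$ for some large $\tau$ and small $s$. With $s'=s/(1-e^{-3\tau/2})$ we get
\[
X_\tau(\Psi_{s'}(y))=\Psi_{s'e^{-3\tau/2}+s}(y)=\Psi_{s'}(y).
\]
So $S$ contains a periodic orbit, which is nonconstant because $V\neq0$ on $S$. Different regular values give different orbits, contrary to the hypothesis.

Thus $V\times\Omega\equiv0$. We claim that $\Omega(z)=0$ at every $z\in Z$. Differentiating the identity at $z$ gives $(DV(z)e)\times\Omega(z)=0$ for all $e$. If $\Omega(z)\neq0$, then $DV(z)e=(\nu\cdot e)\Omega(z)$ for some vector $\nu$. Taking the curl, we find $\Omega(z)=\nu\times\Omega(z)$, which is impossible.

Now let $\Omega(a)\neq0$. Then $V(a)\neq0$, and $\Omega(a)=\lambda V(a)$ with $\lambda\neq0$. By \eqref{push} and \eqref{cauchy},
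\begin{equation}\label{beltrami}
\Omega(X_t(a))=\lambda e^{3t/2}V(X_t(a)).
\end{equation}
The left hand side is bounded. Hence $|V(X_t(a))|\leq Ce^{-3t/2}$, and $|X_t(a)-z|\leq Ce^{-3t/2}$ for some $z\in Z$. Suppose $z$ is not a saddle. The matrix $DV(z)$ is symmetric, with nonnegative eigenvalues of sum $\frac32$, so its norm is at most $\frac32$. It follows that
\[
\frac{d}{dt}\log|V(X_t(a))|\geq-\|DV(X_t(a))\|\geq-\frac32-Ce^{-3t/2}.
\]
Then \eqref{beltrami} shows that $|\Omega(X_t(a))|$ is bounded away from zero, contradicting $\Omega(z)=0$. So the orbit of every point of the open set $\{\Omega\neq0\}$ converges to a saddle. By Lemma~\ref{l:null} this set is empty, and Lemma~\ref{l:irrot} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{arnold} V.~I. Arnold, \emph{Sur la topologie des \'ecoulements stationnaires des fluides parfaits}, C. R. Acad. Sci. Paris \textbf{261} (1965), 17--20.

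\bibitem{bs} A. Bronzi and R. Shvydkoy, \emph{On the energy behavior of locally self-similar blowup for the Euler equation}, Indiana Univ. Math. J. \textbf{64} (2015), 1291--1302.

\bibitem{chae} D. Chae, \emph{Nonexistence of self-similar singularities for the 3D incompressible Euler equations}, Comm. Math. Phys. \textbf{273} (2007), 203--215.

\bibitem{cs} D. Chae and R. Shvydkoy, \emph{On formation of a locally self-similar collapse in the incompressible Euler equations}, Arch. Ration. Mech. Anal. \textbf{209} (2013), 999--1017; arXiv:1201.6009.

\bibitem{cw} D. Chae and J. Wolf, \emph{Energy concentrations and Type I blow-up for the 3D Euler equations}, Comm. Math. Phys. \textbf{376} (2020), 1627--1669.

\bibitem{chen} J. Chen, \emph{Asymptotically self-similar blowup for 3D incompressible Euler with $C^{1,1/3-}$ velocity II: 3D profiles, blowup, and limiting behavior}, arXiv:2605.15130.

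\bibitem{civ} P. Constantin, M. Ignatova and V. Vicol, \emph{On putative self-similarity for incompressible 3D Euler}, arXiv:2602.17570.

\bibitem{civ2} P. Constantin, M. Ignatova and V. Vicol, \emph{Regularity for axisymmetric Navier-Stokes with an Euler length}, arXiv:2609.20762.

\bibitem{elgindi} T.~M. Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$}, Ann. of Math. (2) \textbf{194} (2021), 647--727.

\bibitem{hr} J.~K. Hale and G. Raugel, \emph{Convergence in gradient-like systems with applications to PDE}, Z. Angew. Math. Phys. \textbf{43} (1992), 63--124.

\bibitem{nrs} J. Ne\v{c}as, M. R\r{u}\v{z}i\v{c}ka and V. \v{S}ver\'ak, \emph{On Leray's self-similar solutions of the Navier-Stokes equations}, Acta Math. \textbf{176} (1996), 283--294.

\bibitem{swzz} F. Shao, D. Wei, P. Zhang and Z. Zhang, \emph{Self-similar blow-up solutions of $d$-dimensional incompressible Euler equations with $C^{1,(1-2/d)-}$ velocity}, arXiv:2605.19716.

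\bibitem{shub} M. Shub, \emph{Global Stability of Dynamical Systems}, Springer, New York, 1987.

\bibitem{shv} R. Shvydkoy, \emph{A study of energy concentration and drain in incompressible fluids}, Nonlinearity \textbf{26} (2013), 425--436.

\bibitem{tsai} T.-P. Tsai, \emph{On Leray's self-similar solutions of the Navier-Stokes equations satisfying local energy estimates}, Arch. Rational Mech. Anal. \textbf{143} (1998), 29--51.

\bibitem{yomdin} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987), 285--300.

\end{thebibliography}

\end{document}
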